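\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Pone}{\mathcal{P}_1(G)}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\pp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\VN}{VN}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}

\title{Glimm type and Thoma type theorems for infinite dimensional groups}
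\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Glimm's solution of Mackey's problem beyond locally compact groups. For every Polish group, and every countable inductive limit of such groups, either the unitary dual is a standard Borel space, or all injective factors of types II and III are generated, up to stable isomorphism, by continuous representations. By means of an ergodic form of Choquet's theorem, we prove that type I is equivalent to standardness of the dual for inductive limits of locally compact groups, for closed permutation groups and for isometry groups of locally compact separable metric spaces. We then show that an inductive limit of connected Lie groups can be of type I only if its Lie algebra has an abelian ideal of finite codimension. For real algebraic groups this condition is also sufficient.
\end{abstract}

\maketitle

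\section{Introduction}

The first question about the unitary representations of a group is whether they can be classified. In 1957 G. Mackey conjectured that the dual of a second countable locally compact group is smooth exactly when the group is of type I (cf. \cite{Mac}). J. Glimm proved this in 1961. He also showed that the remaining groups have factor representations of type II and of type III (cf. \cite{Gli}, \cite{BH}). E. Effros gave another proof of the conjecture in 1965, and O. Mar\'echal obtained all infinite hyperfinite factors in 1975 (cf. \cite{Eff}, \cite{Mar}). For countable groups, E. Thoma found the algebraic meaning of the condition: type I amounts to having an abelian subgroup of finite index (cf. \cite{Tho}, \cite{TT}).

For infinite dimensional groups the type has been determined case by case. The unitary group of a Hilbert space is of type I by the work of A. Kirillov and G. Olshanski, and so are the oligomorphic groups by the work of T. Tsankov (cf. \cite{Nee}, \cite{Tsa}). The infinite Heisenberg group and the group $U(\infty)=\bigcup U(n)$ are not (cf. \cite{GW}, \cite{SV}, \cite{Ols}).

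As far as we know, neither Glimm's theorem nor Thoma's had a general counterpart for such groups. The difficulty is the lack of a group $C^*$-algebra. The continuous representations form only a Borel family among the representations of a countable dense subgroup, and both implications of Mackey's conjecture are affected. Glimm's construction may leave the family. Conversely, a direct integral over a smooth family of irreducible representations need not be of type I, as the regular representation of a free group shows. In this paper we overcome both difficulties. We settle Mackey's problem for Polish groups and their inductive limits (Theorems \ref{Tpolish} and \ref{Tglimm}), and we prove the analogue of Thoma's theorem for inductive limits of Lie groups (Theorem \ref{Tthoma}).

The paper is arranged as follows. Section 2 contains two results on a separable $C^*$-algebra: Glimm's construction can be carried out inside any non smooth Borel set of pure states, and every factor state is the barycentre of an ergodic measure on pure states. In section 3 we apply them to groups. In section 4 we treat Lie groups, by bounding the dimension of coadjoint orbits with the Plancherel formula. We close with some remarks and open questions.

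We refer to \cite{Dix}, \cite{BO} and \cite{Phe} for the standard facts on operator algebras and Choquet theory. Effros's argument, combined with the dichotomy of \cite{HKL}, already gives a factor representation which is not of type I when the dual is not smooth, but it does not tell which factor. Our map to the Fermion algebra is a relative version of Glimm's. Theorem \ref{Terg} is related to S. Popa's construction of semiregular maximal abelian subalgebras (cf. \cite{Pop}). The estimates of section 4 are a coarse form of the link between multiplicity one and coisotropy (cf. \cite{GS}), and use wave packets familiar from the orbit method (cf. \cite{NV}).

\section{Definitions and results for pure states}

In this section $A$ is a separable unital $C^*$-algebra, and $\mathcal U$ is a countable dense set of unitaries of $A$. States carry the weak-$*$ topology, in which the pure states form a Polish space. We write $\pi_\pp$ for the G.N.S. representation of $\pp$, and $\omega_\xi$ for the functional defined by a vector $\xi$.

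Two pure states are \emph{equivalent} if their representations are. In that case they are conjugate by a unitary of $A$, by Kadison's transitivity theorem. Otherwise their distance is $2$. Thus $\pp$ and $\psi$ are equivalent if and only if $\|\pp(u^*\cdot u)-\psi\|\leq1$ for some $u\in\mathcal U$, and equivalence is a Borel relation. For unit vectors in an irreducible representation,
\begin{equation}\label{phase}
\min_{|c|=1}\|\xi-c\eta\|\leq 2\big(1-|\la\xi,\eta\ra|^2\big)^{1/2}=\|\omega_\xi-\omega_\eta\|.
\end{equation}

\begin{defi}
An equivalence relation on a standard Borel space is \emph{smooth} if its classes are separated by a sequence of saturated Borel sets.
\end{defi}

Let $X=(\mathbb Z/2)^{\mathbb N}$, and let $\Lambda$ be the subgroup of finitely supported sequences.

\begin{teo}[Harrington, Kechris, Louveau \cite{HKL}]\label{Thkl}
Let $S$ be a Borel subset of a Polish space, with a Borel equivalence relation which is not smooth. Then there is a continuous map $X\to S$ under which $x$ and $y$ have equivalent images if and only if $x-y\in\Lambda$.
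\end{teo}

Until Theorem \ref{Tlocal}, we fix such a map $x\mapsto\pp_x$ with values in the pure states of $A$. For $\gamma\in\Lambda$ and $k\geq1$, the closed sets
$$X(\gamma,k,u)=\{x\ :\ \|\pp_x(u^*\cdot u)-\pp_{x+\gamma}\|\leq1/k\}\qquad(u\in\mathcal U)$$
cover $X$. By Baire's theorem there is a point $z$ which, for every $(\gamma,k)$, is interior to one of them. Let $(\pi,\Hi,\xi)$ be the G.N.S. triple of $\pp_z$.

Let $\F=\overline{\bigcup M_{2^n}}=C(X)\rtimes\Lambda$ be the Fermion algebra. For $w\in X$, let $\delta_w$ be the state of $\F$ which picks in $M_{2^n}$ the diagonal entry indexed by $w|n$. A \emph{frame of order $n$} is a family $(x_s,\eta_s)$, $s\in\{0,1\}^n$, where $x_s\in z+\Lambda$ and $\eta_s\in\Hi$ is a unit vector representing $\pp_{x_s}$. It defines a completely positive map
$$\theta_n:A\to M_{2^n}\subset\F,\qquad\theta_n(b)_{s,t}=\la\pi(b)\eta_t,\eta_s\ra.$$

\begin{lem}\label{Ldouble}
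Given a frame of order $n$, a finite set $F\subset A$ and $\varepsilon>0$, there is a frame of order $n+1$ such that $\|\theta_{n+1}(b)-\theta_n(b)\|<\varepsilon$ for $b\in F$, and such that $x_{s0}$ and $x_{s1}$ are within $\varepsilon$ of $x_s$.
\end{lem}

\begin{proof}
Write $x_s=z+\gamma_s$ and fix $k$. Choose $u_s\in\mathcal U$ and an open neighbourhood $V$ of $z$ contained in all the sets $X(\gamma_s,k,u_s)$. Shrink $V$ so that, for $x\in V$, the point $x+\gamma_s$ is within $\varepsilon$ of $x_s$, and
$$|\pp_x(u_s^*bu_t)-\pp_z(u_s^*bu_t)|<1/k\qquad(b\in F).$$
By (\ref{phase}) there are scalars $c_s$ of modulus one with $\|\eta_s-c_s\pi(u_s)\xi\|\leq1/k$.

Take $y\in V$ outside $z+\Lambda$, and points $y_l\in V\cap(z+\Lambda)$ tending to $y$. Let $\zeta_l\in\Hi$ represent $\pp_{y_l}$. A weak cluster point $\zeta$ of $(\zeta_l)$ satisfies $\omega_\zeta\leq\pp_y$. Since $\pp_y$ is pure and not equivalent to $\pp_z$, we get $\zeta=0$. Hence $\zeta_l\to0$ weakly.

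Put $(x_{s0},\eta_{s0})=(x_s,\eta_s)$ and $x_{s1}=y_l+\gamma_s$. By (\ref{phase}) we can choose $\eta_{s1}$ within $1/k$ of $c_s\pi(u_s)\zeta_l$. For $b\in F$, the entry $(s1,t1)$ of $\theta_{n+1}(b)$ differs from $\theta_n(b)_{s,t}$ by at most $(4\|b\|+1)/k$. The entries $(s0,t1)$ and $(s1,t0)$ are at most $\|b\|/k+o(1)$ as $l\to\infty$. It suffices to take $k$ large, and then $l$ large.
\end{proof}

\begin{pro}\label{Ptheta}
There are a completely positive map $\theta:A\to\F$ and a continuous map $j:X\to X$ such that:
\begin{enumerate}
\item[(i)] $\theta(1)$ is invertible and $\theta(A)$ is dense in $\F$;
\item[(ii)] if $\omega$ is a state of $\F$ and $0\leq\psi\leq\omega\circ\theta$, then $\psi=\omega'\circ\theta$ for a positive functional $\omega'$;
\item[(iii)] $\delta_w\circ\theta=\pp_{j(w)}$ for all $w\in X$.
\end{enumerate}
\end{pro}

\begin{proof}
The completely positive maps $A\to\F$ of norm at most $2$ form a completely metrisable space under pointwise norm convergence. Start from the frame $(z,\xi)$ and apply Lemma \ref{Ldouble} repeatedly, keeping $\|\theta_n(1)-1\|<1/2$. We can arrange that $x_{w|n}$ converges uniformly to a point $j(w)$, and that $\theta_n$ converges to a map $\theta$. This gives (iii) and the invertibility of $\theta(1)$. Moreover, once $\theta_n$ is built, we may prescribe a neighbourhood of it in which $\theta$ will lie. We use this freedom twice.

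The Gram matrix $\theta_n(1)$ is invertible, so the map $W:\mathbb C^{2^n}\to\Hi$ with columns $\eta_s$ is injective. As $\pi$ is irreducible, $\theta_n=W^*\pi(\cdot)W$ is onto $M_{2^n}$. For each matrix unit $e$ choose $b_e$ with $\theta_n(b_e)=e$, and require $\|\theta(b_e)-e\|<8^{-n}$. Then the unit ball of $M_{2^n}$ is within $2^{-n}$ of $\theta(A)$, and (i) follows.

For a map $\theta'$, let $Q(\theta')$ be the compact set of all $\omega\circ\theta'$ with $\omega\geq0$ and $\|\omega\|\leq1$. Fix a metric for the weak-$*$ topology on the ball of radius $2$. Then $Q(\theta')$ depends continuously on $\theta'$ for the Hausdorff distance. An element of $Q(\theta_n)$ is given in $\pi$ by a density operator $W\rho W^*$. A positive functional below it has a density $W\rho'W^*$ with $0\leq\rho'\leq\rho$, so it belongs to $Q(\theta_n)$. By compactness, if $\theta'$ is close enough to $\theta_n$, every positive functional below an element of $Q(\theta')$ is within $1/n$ of $Q(\theta_n)$. We require this of $\theta$. Since $Q(\theta_n)\to Q(\theta)$, we obtain (ii).
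\end{proof}

\begin{lem}\label{Lcomm}
For every state $\omega$ of $\F$, the algebras $\pi_{\omega\circ\theta}(A)'$ and $\pi_\omega(\F)'$ are isomorphic.
\end{lem}

\begin{proof}
Put $\sigma=\pi_\omega$, with cyclic vector $\zeta$. Let $\sigma\circ\theta=V^*\rho(\cdot)V$ be the minimal Stinespring dilation. By (i), $V$ is injective. The formula $\iota(T)\rho(b)V\eta=\rho(b)VT\eta$ defines a unital $*$-homomorphism $\iota:\sigma(\F)'\to\rho(A)'$ (\cite{Arv}, Theorem 1.3.1), and $\iota$ is injective.

Let $R\in\rho(A)'$ with $0\leq R\leq1$, and let $\eta$ be a unit vector. By (ii), the functionals $\la R\rho(\cdot)V\eta,V\eta\ra$ and $\la(1-R)\rho(\cdot)V\eta,V\eta\ra$ have the form $\omega'\circ\theta$ and $\omega''\circ\theta$, with $\omega',\omega''\geq0$. By (i), $\omega'+\omega''=\omega_\eta$. Hence there is a bounded linear map $\Psi$ on $\F$ with
$$\Psi\circ\theta=V^*R\rho(\cdot)V,\qquad0\leq\Psi(c)\leq\sigma(c)\quad(c\geq0).$$
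Applying the inequality to a projection $e$ and to $1-e$, we get $\Psi(e)=\Psi(1)\sigma(e)=\sigma(e)\Psi(1)$. The projections span a dense subspace of $\F$. So $T=\Psi(1)$ lies in $\sigma(\F)'$, and $\Psi=T\sigma$. Thus $V^*(R-\iota(T))\rho(\cdot)V=0$, and $R=\iota(T)$ by minimality. Therefore $\iota$ is onto.

Finally, the projection onto $\overline{\rho(A)V\zeta}$ is $\iota(e)$ for a projection $e\in\sigma(\F)'$ with $e\zeta=\zeta$. Hence $e=1$, and $\rho=\pi_{\omega\circ\theta}$.
\end{proof}

Two factors are \emph{stably isomorphic} if they become isomorphic after tensoring with $\mathcal L(\ell^2)$. In type III this means that they are isomorphic. All factors below have separable predual. We use the following consequence of \cite{Con}, \cite{Kri} and \cite{Haa}: every injective factor of type II or III is isomorphic to $L^\infty(X,\mu)\rtimes\Lambda$ for some ergodic quasi-invariant probability measure $\mu$.

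\begin{teo}\label{Tlocal}
Let $S$ be a Borel set of pure states of $A$ on which equivalence is not smooth, and let $M$ be an injective factor of type II or III. Then some probability measure on $S$ has a barycentre $\pp$ such that $\pi_\pp(A)''$ is stably isomorphic to $M$.
\end{teo}

\begin{proof}
Take $x\mapsto\pp_x\in S$ from Theorem \ref{Thkl}, and $\theta$, $j$ from Proposition \ref{Ptheta}. Write $M=L^\infty(X,\mu)\rtimes\Lambda$ and $\omega=\int\delta_w\,\mu(dw)$. Then $\pi_\omega(\F)''$ is $M$ in standard form, and $\pp=\omega\circ\theta=\int\pp_{j(w)}\,\mu(dw)$. By Lemma \ref{Lcomm}, $\pi_\pp(A)''$ and $M$ have isomorphic commutants. Hence they are stably isomorphic.
\end{proof}

For the opposite implication we need the following refinement of Choquet's theorem.

\begin{teo}\label{Terg}
Every factor state of $A$ is the barycentre of a probability measure on the pure states which gives measure $0$ or $1$ to every saturated Borel set.
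\end{teo}

\begin{proof}
Let $(\pi,\Hi,\xi)$ now be the G.N.S. triple of the factor state $\pp$. Let $N=\pi(A)'$, and let $D$ be a maximal abelian subalgebra of $N$.

(a) We shall choose, for $k\geq1$, finite families $(c_i)_{i\in I_k}$ in $N$ with $\sum c_i^*c_i=1$. For $w\in W_k=I_1\times\dots\times I_k$ put $\xi_w=c_{w_k}\cdots c_{w_1}\xi$. The weights $\|\xi_w\|^2$ define a probability measure $\nu$ on $\prod I_k$.

Let $0\leq l\leq k$ and $v\in I_{l+1}\times\dots\times I_k$. The vector $(\xi_{wv})_{w\in W_l}$ defines, after normalisation, a state $\chi^l_k$ of the matrix algebra $M_{W_l}(A)$. Its squared norm is the probability of $v$. Since the $c_i$ commute with $\pi(A)$, the sequence $(\chi_k^l)_k$ is a martingale with respect to the coordinates $l+1,\dots,k$. It converges almost surely to a state $\chi^l$, which depends only on the coordinates after $l$. The random state $\chi^0$ of $A$ has barycentre $\pp$. We show that its law has the required property for a suitable choice of the $c_i$.

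(b) \emph{Even steps.} Take a strictly convex continuous function on the state space of $M_{W_l}(A)$, and subtract it from its upper envelope. The result $d_l$ is bounded, concave, upper semicontinuous and non negative, and it vanishes exactly at the pure states (\cite{Phe}, section 3).

The decomposition of $\pi$ over $D$ has irreducible components. So the decomposition over $D$ of any vector state of $M_{W_l}(A)$ on $\Hi^{W_l}$ has pure components. By martingale convergence, the mean of $d_l$ over the pieces of such a state tends to $0$ along a generating increasing sequence of finite partitions of unity in $D$. For even $k$ we can therefore take for $(c_i)$ a partition such that $\int d_l(\chi_k^l)\,d\nu<1/k$ for all $l<k$. Jensen's inequality gives $\int d_l(\chi^l)\,d\nu=0$. Hence each $\chi^l$ is almost surely pure.

(c) \emph{Odd steps.} Let $f$ be a normal functional on $N$ with $f(1)=0$. Then $0$ is in the norm closed convex hull of the unitary conjugates of $f$. Indeed, otherwise there is $T\in N$ with $\operatorname{Re}f(u^*Tu)\geq1$ for all unitaries $u\in N$. This is impossible since, by Dixmier's approximation theorem, the closed convex hull of the $u^*Tu$ contains a scalar.

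Apply this successively to finitely many functionals. For odd $k$ we find unitaries $u_i\in N$ and weights $t_i$ of sum $1$ such that the states of $N$
$$\|\xi_w\|^{-2}\sum_it_i\,\omega_{u_i\xi_w}\qquad(w\in W_{k-1},\ \xi_w\neq0)$$
are within $1/k$ of each other. Put $c_i=\sqrt{t_i}\,u_i$. Then every event $E$ which depends only on the coordinates after $k$ satisfies
\begin{equation}\label{tail}
|\nu(E\mid w)-\nu(E)|\leq1/k\qquad(w\in W_{k-1}).
\end{equation}

(d) Write a point of $\prod I_k$ as $(w,v)$ with $w\in W_l$. Almost surely, the entry $(w,w)$ of $\chi^l(v)$ equals $\nu(w\mid v)\chi^0(w,v)$, and $\nu(w\mid v)>0$. The non zero diagonal entries of a pure state of $M_{W_l}(A)$ are multiples of mutually equivalent pure states. So, for a saturated Borel set $S$, the event $\{\chi^0\in S\}$ agrees up to a null set with an event depending only on the coordinates after $l$. This holds for every $l$. By (\ref{tail}) and martingale convergence, its probability is $0$ or $1$.
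\end{proof}

\section{A Glimm type theorem for Polish groups and inductive limits}

Let $G=\bigcup_{n\geq1}G(n)$, where the $G(n)$ are second countable Hausdorff groups and the inclusions $G(n)\to G(n+1)$ are continuous. A function or a representation of $G$ is continuous when its restrictions to all $G(n)$ are. A constant sequence is allowed, so every Polish group is included. Representations of $G$ are unitary and continuous, and act on separable spaces. The group is \emph{of type} I if each of them generates a von Neumann algebra of type I.

Fix a countable subgroup $\Gamma$ whose intersection with each $G(n)$ is dense in $G(n)$. Let $\Pone$ be the set of continuous functions of positive type with $\pp(e)=1$. By restriction, it is the set of states of $C^*(\Gamma)$ which are continuous at $e$ on every $\Gamma\cap G(n)$. This set is Borel. By dominated convergence, it contains the barycentre of every probability measure that it carries. Note also that $\pi(G)''=\pi(\Gamma)''$ for every representation $\pi$ of $G$.

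Let $\Omega$ be the set of pure states in $\Pone$. The dual $\widehat G$ carries Mackey's Borel structure, the quotient of that of the spaces of irreducible representations on fixed Hilbert spaces. It is also the quotient structure of $\Omega$, because the G.N.S. construction is Borel. A smooth orbit relation of a Polish group has a Borel transversal (cf. \cite{Bur}). Applying this to the unitary groups, we see that $\widehat G$ is standard if and only if equivalence is smooth on $\Omega$.

\begin{defi}
The group $G$ has the \emph{face property at} $\pp\in\Pone$ if every probability measure on the states of $C^*(\Gamma)$ with barycentre $\pp$ is carried by $\Pone$.
\end{defi}

\begin{teo}\label{Tpolish}
Let $G$ be as above, for instance any Polish group.
\begin{enumerate}
\item[(i)] If $\widehat G$ is not standard, every injective factor of type {\rm II} or {\rm III} is stably isomorphic to $\pi(G)''$ for some representation $\pi$ of $G$.
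\item[(ii)] All factor representations of $G$ are of type {\rm I} if and only if $\widehat G$ is standard and $G$ has the face property at every factor state in $\Pone$.
\end{enumerate}
\end{teo}

\begin{proof}
Assertion (i) is Theorem \ref{Tlocal} with $S=\Omega$.

Suppose that $\widehat G$ is standard and that the face property holds at a factor state $\pp$. The measure of Theorem \ref{Terg} is then carried by $\Omega$. By smoothness it is carried by the vector states of a single irreducible representation. Hence $\pp$ is normal in that representation, and $\pi_\pp$ is of type I. Every factor representation is quasi-equivalent to a cyclic one, so one implication of (ii) is proved.

Conversely, suppose that all factor representations are of type I. Then $\widehat G$ is standard by (i). A factor state $\pp\in\Pone$ is normal in some irreducible representation $(\pi,\Hi)$ of $G$. Let $\mu$ have barycentre $\pp$. The functionals $\int_E\chi\,\mu(d\chi)$ are dominated by $\pp$. They define a measure with variation $\mu$ and with values in the trace class operators of $\Hi$. This space is a separable dual, so the measure has a density. Testing on $\Gamma$, we see that almost every $\chi$ is normal in $\pi$, and hence continuous.
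\end{proof}

We now give a class of groups for which the face property always holds.

\begin{defi}
A Polish group is \emph{approximately locally compact} if every neighbourhood of $e$ contains a closed subgroup $K$ whose normaliser $N(K)$ is open, with $N(K)/K$ locally compact.
\end{defi}

Locally compact Polish groups have this property, and so do the closed subgroups of the group of all permutations of $\mathbb N$. By \cite{KS}, so do the isometry groups of locally compact separable metric spaces.

\begin{pro}\label{Pface}
If every $G(n)$ is approximately locally compact, then $G$ has the face property at every $\pp\in\Pone$.
\end{pro}

\begin{proof}
Let $\mu$ have barycentre $\pp$. Put $\rho=\int^\oplus\pi_\chi\,\mu(d\chi)$, and let $\xi=(\xi_\chi)$ be the field of cyclic vectors. The vectors $f\rho(\gamma)\xi$, with $f\in L^\infty(\mu)$ and $\gamma\in\Gamma$, are total and have continuous orbit maps. Hence $\rho$ extends to a representation of $G$ commuting with $L^\infty(\mu)$.

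Fix $n$, and choose subgroups $K_j$ of $G(n)$ as in the definition, shrinking to $e$. The projection $P_j$ onto the $K_j$-invariant vectors is decomposable. Since $P_j\xi$ lies in the closed convex hull of $\rho(K_j)\xi$, we have $P_j\xi\to\xi$. The locally compact group $N(K_j)/K_j$ acts on the range of $P_j$, and this action is a direct integral over $\mu$ of continuous representations (\cite{Dix}, 18.7). On the countable group $\Gamma\cap N(K_j)$ they agree almost everywhere with the restrictions of the $\pi_\chi$. As $N(K_j)$ is open, $(P_j\xi)_\chi$ is a continuous vector for $\Gamma\cap G(n)$, for almost every $\chi$. Along a subsequence these vectors tend to $\xi_\chi$, which is therefore continuous too.
\end{proof}

Suppose for a moment that each $G(n)$ is locally compact and is a closed subgroup of $G(n+1)$. We then call $G$ a \emph{limit of locally compact groups}. Consider the convolution algebra of measures and its ideals
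$$\B=\mathbb C\delta_e+\sum_nL^1(G(n)),\qquad\mathcal J_n=\sum_{k\geq n}L^1(G(k)).$$
This algebra has more representations than $G$. For compact groups the enlargement is that of \cite{SV}. In dual form, as a cone of subprojective systems, it is used for Gelfand pairs in \cite{Rab}.

An approximate unit of $L^1(G(n))$ is one for $\mathcal J_n$. So an irreducible $*$-representation of $\B$ which vanishes on no $\mathcal J_n$ is non degenerate on each $L^1(G(n))$. It gives compatible representations of the $G(n)$, and thus comes from an irreducible representation of $G$.

\begin{teo}\label{Tglimm}
Suppose that every $G(n)$ is approximately locally compact. The following are equivalent:
\begin{enumerate}
\item[(a)] $G$ is of type {\rm I};
\item[(b)] $G$ has no factor representation of type {\rm II};
\item[(c)] $G$ has no factor representation of type {\rm III};
\item[(d)] $\widehat G$ is standard.
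\end{enumerate}
For a limit of locally compact groups they are also equivalent to each of the following:
\begin{enumerate}
\item[(e)] for every irreducible $\pi$ there is $n$ such that $\pi(C^*(G(n)))$ contains a non zero compact operator;
\item[(f)] two irreducible representations whose restrictions to each $G(n)$ are weakly equivalent are equivalent.
\end{enumerate}
\end{teo}

\begin{proof}
Clearly (a) implies (b) and (c), and each of these implies (d) by Theorem \ref{Tpolish}. Assume (d). By Theorem \ref{Tpolish} and Proposition \ref{Pface}, all factor representations are of type I. By Proposition \ref{Pface} again, the central measure of any $\pp\in\Pone$ is carried by $\Pone$. Hence $\pi_\pp$ is of type I, and (a) holds.

(d) $\Rightarrow$ (e). Suppose that (e) fails for $\pi$. Let $B$ be the closure of $\pi(\B)$, and $B_n$ the closure of the image of $\mathbb C\delta_e+\sum_{k\leq n}L^1(G(k))$. Since $\pi(C^*(G(n)))$ is a non degenerate ideal of $B_n$, the algebra $B_n$ has no non zero compact operator. The map to the Calkin algebra is thus isometric on every $B_n$, and so on $B$.

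Let $Y$ be the Polish space of pure states of $B$ which vanish on no $\mathcal J_n$. Equivalence is smooth on $Y$, by (d). Its classes are the orbits of the unitary group of $B$, and the class of vector states of $\pi$ is dense. So every saturated Borel set is meagre or comeagre, and by smoothness some class is comeagre. This class is a countable union of closed sets $\{\psi:\|\psi-\psi_0\|\leq1\}$, with $\psi_0$ in the class. One of them has an interior point, which we may take to be a vector state $\omega_\xi$ of $\pi$. Then $\psi_0$ is a vector state of $\pi$ too. By Glimm's lemma (\cite{BO}, 1.4.11), $\omega_\xi=\lim\omega_{\xi_k}$ for an orthonormal sequence $(\xi_k)$. But $\|\omega_{\xi_k}-\psi_0\|\to2$ by (\ref{phase}), a contradiction.

(e) $\Rightarrow$ (f). The two representations give the same seminorm on $\B$. An irreducible representation whose image contains the compact operators is determined by its kernel (\cite{Dix}, 4.1.10).

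(f) $\Rightarrow$ (d). The Borel functions $\pi\mapsto\|\pi(f)\|$, with $f$ in countable dense subsets of the spaces $L^1(G(n))$, separate the points of $\widehat G$.
\end{proof}

\section{A Thoma type theorem for inductive limits of Lie groups}

For a locally compact group $L$, let $\VN(L)$ be the von Neumann algebra of the left regular representation $\lambda$. If $H$ is a closed subgroup, then $\VN(H)\subset\VN(L)$. A projection $p$ is \emph{abelian} in $\VN(L)$ if $p\VN(L)p$ is commutative.

\begin{pro}\label{Pab}
Let $G$ be a limit of locally compact groups which is of type {\rm I}, and let $f\in\B$ be non zero. There are $n$ and a projection $p\in\VN(G(n))$ such that $p\lambda(f)\neq0$, and such that $p$ is abelian in $\VN(G(m))$ for all $m\geq n$.
\end{pro}

\begin{proof}
Let $B$ be the completion of $\B$ for the norm of $\bigcup_m\VN(G(m))$. It acts isometrically by multiplication on the closure of each $\mathcal J_n$, so these ideals are essential. The representations which vanish on none of them form a dense $G_\delta$ set in the Baire space $\widehat B$. By Theorem \ref{Tglimm} (e), each of them has a rank one projection in its image.

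Let $b$ run over the elements $(b_0-\frac12)_+$, where $b_0$ belongs to a countable dense set of selfadjoint elements. The sets $\{\sigma:\operatorname{rank}\sigma(b)=1\}$ are locally closed, and they cover our $G_\delta$ set. So one of them contains the spectrum of a non zero ideal $I$, which we may take inside the ideal generated by $f$. A non zero positive element $b_1\in bIb$ has rank at most one in every irreducible representation of $B$. As $b_1$ lies in the ideal generated by $f$, there is $y\in B$ such that $b_2=fyb_1y^*f^*$ has norm $1$. Then $b_2$ also has rank at most one, and $(b_2-\frac12)_+f\neq0$.

Choose a selfadjoint $b_3\in\B$, with $\|b_3-b_2\|<1/4$, so close to $b_2$ that $a=(b_3-\frac12)_+$ satisfies $af\neq0$. Then $a$ has rank at most one everywhere, so $aBa$ is commutative. Take $n$ such that $b_3$ and $f$ are carried by $G(n)$. The support $p$ of $a$ has the required properties, because $L^1(G(m))$ is weakly dense in $\VN(G(m))$.
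\end{proof}

We next study this situation at one finite level. Let $L$ be a connected Lie group of dimension $\ell$, and $H$ a closed connected subgroup of dimension $h$, with Lie algebras $\fl$ and $\fh$. Let $p\in\VN(H)$ be a non zero projection which is abelian in $\VN(L)$, and let $z$ be its central support in $\VN(L)$. We look for bounds which depend on $h$ only.

\begin{lem}\label{Luni}
Let $\widetilde L=\R\rtimes L$, where $g$ acts on $\R$ by $(\det\Ad g)^{-1}$. Then $\widetilde L$ is unimodular, and $p$ is abelian in $\VN(\widetilde L)$.
\end{lem}

\begin{proof}
The first assertion is clear. Let $Q$ be the selfadjoint generator of $\lambda|_\R$. The algebra $\VN(\widetilde L)$ is generated by $\VN(L)$, the central element $\operatorname{sign}Q$, and the unitaries $|Q|^{is}$. Up to the sign of $s$, the latter implement the modular group $\lambda(g)\mapsto\Delta(g)^{is}\lambda(g)$ of the Plancherel weight. This group fixes $z$. On the type I algebra $\VN(L)z$ it is implemented by a one parameter group $u_s\in\VN(L)z$, and then $u_s^*|Q|^{is}$ is central. So $\VN(\widetilde L)z$ is generated by $\VN(L)z$ and central elements.
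\end{proof}

In the next two lemmas $L$ is unimodular. Write $\VN(L)z=\int^\oplus\mathcal L(\Hi_\pi)\,\mu(d\pi)$, where the $\pi$ are irreducible representations of $L$ and the Plancherel trace is $\int\Tr\,d\mu$. Then $\pi(p)$ has rank one almost everywhere, and
\begin{equation}\label{planch}
\int\|\pi(y)\|_{HS}^2\,\mu(d\pi)\leq\|y\|_2^2\qquad(y\in L^1(L)\cap L^2(L)).
\end{equation}
Fix a complement $\fm$ of $\fh$ in $\fl$, a function $\chi\in C_c^\infty(\fl)$ equal to $1$ near $0$, and a Schwartz function $\psi$ on $\fl$ with $\int_\fh\psi\neq0$. For large $R$ define $x_R\in C_c^\infty(L)$, supported near $e$, by
$$x_R(\exp Y)=R^\ell\,\psi(RY)\,\chi(\sqrt R\,Y).$$
Its $L^1$ norm is bounded. Below, $c$ and $C$ are positive constants independent of $R$ and $\pi$.

\begin{lem}\label{Llow}
Let $q\in\VN(H)p$ be non zero. There is $\kappa$ such that, for large $R$, the set
$$\Pi_R=\{\pi\ :\ \|\pi(x_R)\pi(q)\|\geq R^{-\kappa}\}$$
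satisfies $\mu(\Pi_R)\geq cR^{\ell-h}$.
\end{lem}

\begin{proof}
Since $\pi(q)$ has rank at most one,
$$\int\|\pi(x_R)\pi(q)\|^2\,\mu(d\pi)=\|q^*x_R^*\|_{L^2(L)}^2.$$
Near $H$ use the coordinates $k\exp Y$, with $k\in H$ and $Y\in\fm$ small. The Haar measure is the product of a left Haar measure of $H$ and a smooth positive density in $Y$, and $q^*$ acts on the variable $k$. Put
$$e_{R,Y}(k)=R^{h-\ell}x_R^*\big(k\exp(Y/R)\big).$$
Then
$$\|q^*x_R^*\|^2\geq cR^{\ell-h}\int_{|Y|\leq1}\|q^*e_{R,Y}\|_{L^2(H)}^2\,dY.$$
For fixed $Y$, the functions $e_{R,Y}$ are bounded in $L^1(H)$ and their supports shrink to $e$. Substituting $k=\exp(Z/R)$, we see that their integrals tend to $m(Y)=\int_\fh\overline{\psi(-Z-Y)}\,dZ$, which is not zero for small $Y$. Choose $u\in C_c(H)$ with $q^*u\neq0$. Right convolution by $u$ is bounded and commutes with $q^*$, and $(q^*e_{R,Y})*u\to m(Y)q^*u$. By Fatou's lemma, $\|q^*x_R^*\|^2\geq cR^{\ell-h}$.

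A parametrix of an elliptic operator of high order gives $\delta_e=P*e_1+e_2$, with $P$ in the enveloping algebra and $e_1,e_2\in C_c(L)$. So $x_R=(x_R*P)*e_1+x_R*e_2$. By (\ref{planch}) and the Cauchy-Schwarz inequality, $\int\|\pi(x_R)\|\,\mu(d\pi)\leq R^{\kappa-1}$ for some $\kappa$. With this $\kappa$, the complement of $\Pi_R$ contributes at most $\|q\|/R$ to the first integral of the proof. The integrand is bounded, and the lemma follows.
\end{proof}

\begin{lem}\label{Lup}
Suppose that, for large $R$, each $\pi\in\Pi_R$ has a family of smooth unit vectors $v_T$, indexed by a probability space, such that
$$\iint|\la v_T,v_{T'}\ra|^2\,dT\,dT'\leq CR^{-d},$$
$$\|d\pi(X)v_T\|\leq CR^{1+1/\ell}|X|\quad(X\in\fm),\qquad\|d\pi(X)v_T\|\leq CR^3|X|\quad(X\in\fh).$$
Then $d\leq3h+1$.
\end{lem}

\begin{proof}
Let $y_R$ be the indicator function, normalised in $L^1$, of
$$\{\exp(X+Z)\ :\ X\in\fm,\ |X|\leq\varepsilon R^{-1-1/\ell},\ Z\in\fh,\ |Z|\leq\varepsilon R^{-3}\}.$$
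Then $\|y_R\|_2^2\leq CR^{\ell+2h+1}$. For a small fixed $\varepsilon$ we have $\|\pi(y_R)v_T-v_T\|\leq1/2$. Let $S$ be the average of the rank one projections onto the $v_T$. Then $|\Tr(S\pi(y_R))|\geq1/2$ and $\|S\|_{HS}^2\leq CR^{-d}$. Hence $\|\pi(y_R)\|_{HS}^2\geq cR^d$ on $\Pi_R$. By (\ref{planch}) and Lemma \ref{Llow}, $R^{\ell-h+d}\leq CR^{\ell+2h+1}$.
\end{proof}

The \emph{rank} of a linear form $\xi$ on a Lie algebra is the rank of the alternating form $\xi([\cdot,\cdot])$. In finite dimension it is the dimension of the coadjoint orbit of $\xi$.

\begin{pro}\label{Prank}
Every $\xi_0\in\fl^*$ which vanishes on $\fh$ has rank at most $12h+4$.
\end{pro}

\begin{proof}
By Lemma \ref{Luni} we may suppose $L$ unimodular, since pulling back to $\widetilde L$ preserves the rank. Let $r$ be the rank of $\xi_0$. There are a ball $O$ around $\xi_0$, and a ball $V_0$ in an $r$-dimensional complement of the stabiliser of $\xi_0$, such that the forms $\xi_T=\Ad^*(\exp T)\xi$ satisfy
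$$|\xi_T-\xi_{T'}|\geq c|T-T'|\qquad(\xi\in O,\ T,T'\in V_0).$$
Take $\psi(Y)=\int\beta(\xi)e^{-i\xi(Y)}d\xi$, where $\beta\in C_c^\infty(O)$, $\beta\geq0$ and $\beta(\xi_0)>0$. Then $\int_\fh\psi$ is a positive multiple of $\int_{\fh^\perp}\beta$, so it is not zero. We have
$$x_R=R^{\ell/2}\int\beta(\xi)f_\xi\,d\xi,\qquad f_\xi(\exp Y)=R^{\ell/2}\chi(\sqrt R\,Y)e^{-iR\xi(Y)}.$$

Now $d\pi(X)\pi(f)=\pi(\widetilde Xf)$, where in exponential coordinates $\widetilde X$ is $-\partial_X$ plus a smooth vector field vanishing at $0$. Hence $\widetilde X-iR\xi(X)$ sends a function $a(\sqrt R\,Y)e^{-iR\xi(Y)}$, with $a$ in a bounded subset of $C_c^\infty(\fl)$, to $\sqrt R$ times a function of the same kind. For $X$ in a bounded set and every $k$, this gives
$$\big\|\big(d\pi(X)-iR\xi(X)\big)^k\pi(f_\xi)\big\|\leq C_kR^{k/2}.$$

Apply Lemma \ref{Llow} with $q=p$, and put $\kappa'=\kappa+\ell/2$. For $\pi\in\Pi_R$ there is $\xi\in O$ with $\|\pi(f_\xi)\|\geq cR^{-\kappa'}$. Let $v$ be the normalised image under $\pi(f_\xi)$ of a vector at which the norm is almost attained. Put $v_T=\pi(\exp T)v$, with $T$ uniformly distributed in $V_0$. Then
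\begin{equation}\label{mom}
\big\|\big(d\pi(X)-iR\xi_T(X)\big)^kv_T\big\|\leq C_kR^{\kappa'+k/2}\qquad(|X|\leq1).
\end{equation}
Taking $k\geq2\kappa'$ and using H\"older's inequality for the spectral measure, we get $\|d\pi(X)v_T\|\leq CR|X|$.

By (\ref{mom}), the spectral measure of $-i\,d\pi(X)$ at $v_T$ has mass $O(R^{2\kappa'-k/3})$ outside the interval of centre $R\xi_T(X)$ and radius $R^{2/3}$. If $|T-T'|\geq R^{-1/4}$, the intervals of $T$ and $T'$ are disjoint for a suitable $X$. So $\la v_T,v_{T'}\ra$ is then smaller than any power of $1/R$. The remaining pairs have probability $O(R^{-r/4})$. Lemma \ref{Lup} gives $r/4\leq3h+1$.
\end{proof}

This bound says nothing about a Heisenberg group whose centre lies in $H$. That case needs a second estimate.

\begin{pro}\label{Pheis}
Let $\fz\subset\fa$ be ideals of $\fl$ with
$$[\fa,\fa]\subset\fz\subset\fh,\qquad[\fa,\fz]=0,\qquad\fl=\fh+\fa.$$
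Let $E$ be the spectral measure on $\fz^*$ of $Z\mapsto\lambda(\exp Z)$. Suppose that $E(O)p\neq0$ for every neighbourhood $O$ of a point $\eta_0$. Then the form $\eta_0([\cdot,\cdot])$ on $\fa$ has rank at most $3h+1$.
\end{pro}

\begin{proof}
We may suppose $L$ unimodular, replacing $L$ by $\widetilde L$ and $\fa$ by $\R\oplus\fa$; the nilpotent ideal $\fa$ acts trivially on $\R$. Choose $\fm\subset\fa$. Let $r$ be the rank in question. Choose $V\subset\fa$ of dimension $r$, and a closed ball $O_1$ centred at $\eta_0$, such that $\eta([\cdot,\cdot])$ is non degenerate on $V$ for all $\eta\in O_1$. Let $O$ be the ball of half the radius, and apply Lemma \ref{Llow} with $q=E(O)p$.

For $\pi\in\Pi_R$, let $v$ be a unit vector in the range of the rank one operator $\pi(x_R)\pi(q)$. As $\fz$ is an ideal and the support of $x_R$ shrinks to $e$, the $\fz$-spectrum of $v$ lies in $O_1$ for large $R$. In particular $\|d\pi(Z)v\|\leq C|Z|$ for $Z\in\fz$. For $|X|\leq1$ we have $\|\widetilde X^kx_R\|_1\leq C_kR^k$, so $\|d\pi(X)^kv\|\leq C_kR^{\kappa+k}$. Taking $k\geq\kappa\ell$, we get $\|d\pi(X)v\|\leq CR^{1+1/\ell}|X|$ on $\fl$.

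Put $v_T=\pi(\exp T)v$, with $T$ uniformly distributed in the ball of radius $R$ of $V$. Then
$$d\pi(X)v_T=\pi(\exp T)\,d\pi\big(X-[T,X]+\tfrac12[T,[T,X]]\big)v.$$
For $X\in\fa$ the first bracket lies in $\fz$ and the second vanishes. For $X\in\fh$ the first lies in $\fa$ and the second in $\fz$. This gives the two derivative bounds of Lemma \ref{Lup}.

Decompose the restriction of $\pi$ to $\exp\fa$ over the characters $\eta$ of $\fz$. The vector $v$ becomes a field of unit vectors $v_\eta$ over a probability measure $\nu$ on $O_1$, and
$$|\la v_T,v_{T'}\ra|^2\leq\int|\la\pi_\eta(\exp(T-T'))v_\eta,v_\eta\ra|^2\,\nu(d\eta).$$
On $V$, each $\pi_\eta$ is a multiple of a Schr\"odinger representation, by the Stone-von Neumann theorem. The orthogonality relations give $\int_V|\la\pi_\eta(\exp T)v_\eta,v_\eta\ra|^2dT\leq C$, uniformly on $O_1$. So Lemma \ref{Lup} applies with $d=r$.
\end{proof}

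The first step of the next proof is the argument of M. Duflo and M. Vergne (cf. \cite{DV}).

\begin{lem}\label{Lalg}
If the linear forms on a real Lie algebra $\fq$ have bounded rank, then $\fq$ has an abelian ideal of finite codimension.
\end{lem}

\begin{proof}
Let $\xi$ have maximal rank. Let $\mathfrak b$ be the kernel of $\xi([\cdot,\cdot])$, and $V$ a complement. For independent $X,Y\in\mathfrak b$ and any $\eta$, the Pfaffian of $(\xi+t\eta)([\cdot,\cdot])$ on $V\oplus\R X\oplus\R Y$ vanishes for all $t$. Its derivative at $t=0$ is a non zero multiple of $\eta([X,Y])$. Hence $\mathfrak b$ is abelian.

The elements $X$ for which $\operatorname{ad}X$ has finite rank form an ideal $\mathfrak c$, which contains $\mathfrak b$. It is spanned by $\mathfrak b$ and finitely many elements, whose centralisers have finite codimension. So the centre of $\mathfrak c$ has finite codimension, and it is an ideal of $\fq$.
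\end{proof}

We can now prove the analogue of Thoma's theorem.

\begin{teo}\label{Tthoma}
Let $G=\bigcup G(n)$, where each $G(n)$ is a connected Lie group, closed in $G(n+1)$. Let $\fg=\bigcup\fg(n)$ be its Lie algebra.
\begin{enumerate}
\item[(i)] If $G$ is of type {\rm I}, then $\fg$ has an abelian ideal of finite codimension.
\item[(ii)] The converse holds if the $G(n)$ are the identity components of real linear algebraic groups and the inclusions are algebraic.
\end{enumerate}
\end{teo}

\begin{proof}
(i) Apply Proposition \ref{Pab} with $f=\delta_e$, and then Proposition \ref{Prank} to $G(n)\subset G(m)$ for all $m$. The forms on $\fg$ which vanish on $\fg(n)$ have bounded rank. The forms of finite rank thus constitute a $G$-invariant subspace containing $\fg(n)^\perp$. This subspace is $\fn^\perp$ for an ideal $\fn\subset\fg(n)$ of $\fg$. The rank is subadditive, so it is bounded on $\fn^\perp$. By Lemma \ref{Lalg}, $\fg/\fn$ has an abelian ideal $\fa_0/\fn$ of finite codimension.

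Let $\fa$ be the centraliser of $\fn$ in $\fa_0$, and let $\fz=\fa\cap\fn$. These are ideals of $\fg$, with $[\fa,\fa]\subset\fz$ and $[\fa,\fz]=0$. The first has finite codimension and the second has finite dimension. Let $W$ be the subspace of those $\eta\in\fz^*$ for which $\eta([\cdot,\cdot])$ has finite rank on $\fa$. If $W=\fz^*$, the centre of $\fa$ has finite codimension, and it is the required ideal.

Suppose $W\neq\fz^*$. Choose $Z\in\fz$ annihilated by $W$, with $\exp Z\neq e$, and a non zero $f\in\B$ of the form $(\delta_{\exp Z}-\delta_e)*f_0$. Proposition \ref{Pab} gives a new $n$ and a projection $p$ with $p(\lambda(\exp Z)-1)\neq0$. Hence $E(\fz^*\setminus W)p\neq0$. So there is $\eta_0\notin W$ with $E(O)p\neq0$ for all its neighbourhoods $O$. Increase $n$ so that $\fz\subset\fg(n)$ and $\fg=\fg(n)+\fa$. By Proposition \ref{Pheis}, the rank of $\eta_0([\cdot,\cdot])$ on $\fa\cap\fg(m)$ is at most $3\dim G(n)+1$ for every $m\geq n$. This contradicts $\eta_0\notin W$.

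(ii) Let $\fa$ be an abelian ideal of finite codimension, and put $\fa(n)=\fa\cap\fg(n)$. We may suppose $\fg=\fg(1)+\fa$. Let $\pi$ be a factor representation of $G$. By Kolmogorov's theorem, $\pi\circ\exp|_\fa$ has a spectral measure $E$ on $\fa^*=\varprojlim\fa(n)^*$. The algebra $\pi(G)''$ is generated by $E$ and $\pi(G(1))$.

The action of $G(1)$ on $\fa(n)^*$ is algebraic, so its orbits are locally closed and countably separated. Since $\pi$ is a factor representation, the image of $E$ on $\fa(n)^*$ is carried by one orbit $O_n$. The stabilisers of a compatible sequence of points of the $O_n$ are cut out by decreasing algebraic subgroups, so they are eventually equal to one group $S$. Therefore $\varprojlim O_n$ is the single orbit $G(1)/S$. By Mackey's imprimitivity theorem, $\pi(G)'$ is isomorphic to the commutant of a representation of $S$. The group $S$ has finite index in a real algebraic group, so it is of type I (cf. \cite{Dix2}). Hence $\pi$ is of type I, and we conclude by Theorem \ref{Tglimm}.
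\end{proof}

Together with Theorems \ref{Tpolish} and \ref{Tglimm}, this gives the following.

\begin{cor}
Let $G$ be a limit of connected Lie groups as in Theorem \ref{Tthoma}. Suppose that $\fg$ has no abelian ideal of finite codimension, as happens when $\fg$ is simple and infinite dimensional. Then $\widehat G$ is not countably separated, and every injective factor of type {\rm II} or {\rm III} is stably isomorphic to $\pi(G)''$ for some representation $\pi$.
\end{cor}

\section{Remarks and open questions}

(1) For an arbitrary Polish group, a standard dual does not imply type I. Let $G$ be the group of measurable maps from $[0,1]$ to the free group $F_2$, with convergence in measure. In a given representation, the maps supported by a sufficiently short interval have a common non zero fixed vector. They form a normal subgroup, so they act trivially if the representation is a factor representation. Hence $\widehat G$ is a point. But the natural representation on $L^2([0,1],\ell^2(F_2))$ is not of type I. So Theorem \ref{Tglimm} needs a hypothesis such as the face property.

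(2) Some hypothesis is needed in Theorem \ref{Tthoma} (ii), since there are finite dimensional connected Lie groups, such as Mautner's group, which are not of type I. In general, condition (e) of Theorem \ref{Tglimm} decides the question. We do not know the analogue of Theorem \ref{Tthoma} for inductive limits of $p$-adic groups.

(3) By Lemma \ref{Lcomm}, every pure state of $\F$ gives an irreducible representation of $\Gamma$. For a general Polish group, our argument gives continuity only for the classes of the states $\delta_w$. We do not know whether a Polish group can have a dual which is not standard and yet admits a classification by countable structures.

\begin{thebibliography}{99}

\bibitem{Arv} W. Arveson, \emph{Subalgebras of $C^*$-algebras}, Acta Math. 123 (1969).

\bibitem{BH} B. Bekka, P. de la Harpe, \emph{Unitary representations of groups, duals, and characters}, Amer. Math. Soc., 2020; arXiv:1912.07262.

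\bibitem{BO} N. Brown, N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{Bur} J. Burgess, \emph{A selection theorem for group actions}, Pacific J. Math. 80 (1979).

\bibitem{Con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem{Dix} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

\bibitem{Dix2} J. Dixmier, \emph{Sur les repr\'esentations unitaires des groupes de Lie alg\'ebriques}, Ann. Inst. Fourier 7 (1957).

\bibitem{DV} M. Duflo, M. Vergne, \emph{Une propri\'et\'e de la repr\'esentation coadjointe d'une alg\`ebre de Lie}, C. R. Acad. Sci. Paris 268 (1969).

\bibitem{Eff} E. Effros, \emph{Transformation groups and $C^*$-algebras}, Ann. of Math. 81 (1965).

\bibitem{GW} L. G{\aa}rding, A. Wightman, \emph{Representations of the commutation relations}, Proc. Nat. Acad. Sci. U.S.A. 40 (1954).

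\bibitem{Gli} J. Glimm, \emph{Type I $C^*$-algebras}, Ann. of Math. 73 (1961).

\bibitem{GS} V. Guillemin, S. Sternberg, \emph{Multiplicity-free spaces}, J. Differential Geom. 19 (1984).

\bibitem{Haa} U. Haagerup, \emph{Connes' bicentralizer problem and uniqueness of the injective factor of type $\mathrm{III}_1$}, Acta Math. 158 (1987).

\bibitem{HKL} L. Harrington, A. Kechris, A. Louveau, \emph{A Glimm-Effros dichotomy for Borel equivalence relations}, J. Amer. Math. Soc. 3 (1990).

\bibitem{Kri} W. Krieger, \emph{On ergodic flows and the isomorphism of factors}, Math. Ann. 223 (1976).

\bibitem{KS} A. Kwiatkowska, S. Solecki, \emph{Spatial models of Boolean actions and groups of isometries}, Ergodic Theory Dynam. Systems 31 (2011).

\bibitem{Mac} G. Mackey, \emph{Borel structure in groups and their duals}, Trans. Amer. Math. Soc. 85 (1957).

\bibitem{Mar} O. Mar\'echal, \emph{Une remarque sur un th\'eor\`eme de Glimm}, Bull. Sci. Math. 99 (1975).

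\bibitem{Nee} K.-H. Neeb, \emph{Unitary representations of unitary groups}, arXiv:1308.1500.

\bibitem{NV} P. Nelson, A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

\bibitem{Ols} G. Olshanski, \emph{Unitary representations of infinite dimensional pairs $(G,K)$ and the formalism of R. Howe}, in Representation of Lie groups and related topics, Gordon and Breach, 1990.

\bibitem{Phe} R. Phelps, \emph{Lectures on Choquet's theorem}, second edition, Springer, 2001.

\bibitem{Pop} S. Popa, \emph{On a problem of R. V. Kadison on maximal abelian $*$-subalgebras in factors}, Invent. Math. 65 (1981).

\bibitem{Rab} M. Rabaoui, \emph{A Bochner type theorem for inductive limits of Gelfand pairs}, Ann. Inst. Fourier 58 (2008).

\bibitem{SV} \c{S}. Str\u{a}til\u{a}, D. Voiculescu, \emph{Representations of AF-algebras and of the group $U(\infty)$}, Lecture Notes in Math. 486, Springer, 1975.

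\bibitem{Tho} E. Thoma, \emph{Eine Charakterisierung diskreter Gruppen vom Typ I}, Invent. Math. 6 (1968).

\bibitem{TT} F. E. Tonti, A. T\"ornquist, \emph{A short proof of Thoma's theorem on type I groups}, arXiv:1904.08313.

\bibitem{Tsa} T. Tsankov, \emph{Unitary representations of oligomorphic groups}, Geom. Funct. Anal. 22 (2012).

\end{thebibliography}

\end{document}
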